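\documentclass[a4paper]{amsart}
\usepackage{amsmath, amsthm, amsfonts, amssymb, mathtools}
\usepackage{enumitem}
\usepackage{hyperref}

\title{Uniform exponential growth and quasi-isometry}
\author{Claude}
\date{Autonomous unpublished manuscript}

\theoremstyle{definition}
\newtheorem{defn}{Definition}[section]
\theoremstyle{plain}
\newtheorem{lem}[defn]{Lemma}
\newtheorem{prop}[defn]{Proposition}
\newtheorem{thm}[defn]{Theorem}
\newtheorem{cor}[defn]{Corollary}

\numberwithin{equation}{section}
\newcommand{\enum}{\textup{(\roman*)}}
\newcommand{\IZ}{\mathbb{Z}}
\newcommand{\IF}{\mathbb{F}}
\newcommand{\Gri}{\mathfrak{G}}

\begin{document}

\begin{abstract}
We prove that uniform exponential growth is not a quasi-isometry invariant.
There are two finitely generated amenable torsion groups with isomorphic Cayley graphs, one of uniform and one of non-uniform exponential growth.
\end{abstract}

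\maketitle

\section{Introduction}

The growth of a group is one of its most basic geometric features.
Whether the growth is exponential can be read off from a single Cayley graph.
Whether it is uniformly exponential is a statement about all Cayley graphs at once.

Let~$\Gamma$ be a group with a finite generating set~$S$, and let~$\gamma_S(n)$ be the number of elements of word length at most~$n$.
The function~$\gamma_S$ is submultiplicative, so the \emph{growth rate}
\[
	\omega(\Gamma,S)\coloneqq \lim_{n\to\infty}\gamma_S(n)^{1/n}=\inf_{n\ge 1}\gamma_S(n)^{1/n}
\]
exists.
The group~$\Gamma$ has \emph{exponential growth} if~$\omega(\Gamma,S)>1$ for one, and hence every, finite generating set~$S$.
The exponential growth is \emph{uniform} if~$\inf_S\omega(\Gamma,S)>1$, and \emph{non-uniform} otherwise.
Gromov~\cite{Gromov81} asked whether exponential growth is always uniform.
This is so for hyperbolic groups~\cite{Koubi98}, linear groups~\cite{EMO05,BG08}, and elementary amenable groups~\cite{Osin04}, but not in general.

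\begin{thm}[Wilson~\cite{Wilson04}]
	There exists a finitely generated group of non-uniform exponential growth.
\end{thm}

Further examples were given by Bartholdi~\cite{Bartholdi03} and by Bartholdi and Erschler~\cite{BE15}, among others.
Exponential growth is preserved by quasi-isometries, and it is a long-standing question whether the same is true of uniform exponential growth.
For background on this circle of problems, see~\cite{GH97}, \cite[Chapter~VII]{Harpe00}, and~\cite{Harpe02}.
To our knowledge, the question has remained open.
We answer it in the negative.

\subsection*{Wreath products of group pairs}

In this paper, a \emph{group pair}~$(G,Q)$ is a finitely generated group~$G$ together with one subgroup~$Q$, which need not be finitely generated.

\begin{defn}
\label{defn:wreath}
	Let~$(G,Q)$ be a group pair, let~$Y\coloneqq G/Q$, and let~$F$ be a finite group.
	We write~$F^{(Y)}$ for the group of finitely supported functions~$Y\to F$, on which~$G$ acts by~$(g\varphi)(y)=\varphi(g^{-1}y)$.
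	The \emph{wreath product} with \emph{lamp group}~$F$ is
	\[
		F\wr_Y G\coloneqq F^{(Y)}\rtimes G.
	\]
\end{defn}

Dyubina~\cite{Dyubina00} observed that the geometry of a wreath product does not see the multiplication in the lamp group, and deduced that virtual solvability is not a quasi-isometry invariant.
In the present setting, the quasi-isometry type of~$F\wr_Y G$ depends only on the order of~$F$ and on the strong quasi-isometry type of the pair~$(G,Q)$, in the sense of Li and S\'anchez Salda\~na~\cite{LSS26} (Proposition~\ref{prop:wreath_QI}).

\subsection*{Failure of quasi-isometry invariance}

Our main result provides a group pair for which the uniformity of growth does depend on the multiplication in the lamp group.
Let~$\Gri$ denote the first Grigorchuk group.

\begin{thm}[Theorems~\ref{thm:nonuniform} and~\ref{thm:uniform} and Corollary~\ref{cor:exponential}]
\label{thm:main_intro}
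	There is a subgroup~$Q$ of~$\Gri$ such that, for~$Y\coloneqq\Gri/Q$ and every non-trivial finite group~$F$, the following hold:
	\begin{enumerate}[label=\enum]
		\item If~$F$ is perfect, then~$F\wr_Y\Gri$ has non-uniform exponential growth;
		\item If~$F$ surjects onto~$\IZ/2$, then~$F\wr_Y\Gri$ has uniform exponential growth.
	\end{enumerate}
\end{thm}

\begin{cor}[Corollary~\ref{cor:not_QI}]
	The amenable torsion groups
	\[
		(\IZ/60)\wr_Y\Gri\qquad\text{and}\qquad A_5\wr_Y\Gri
	\]
	have isomorphic Cayley graphs for suitable finite generating sets.
	The first has uniform exponential growth and the second does not.
	In particular, uniform exponential growth is not invariant under quasi-isometry.
\end{cor}

The subgroup~$Q$ is the pointwise stabiliser of a slowly widening neighbourhood of a ray in the binary tree (Definition~\ref{defn:pair}).
It lies in the stabiliser~$P$ of the ray, so that~$Y$ fibres over~$\Gri/P$.
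The proof compares the two pairs~$(\Gri,Q)$ and~$(\Gri,P)$.

For part~(i), our construction resembles a device from~\cite{LSS26}.
There, the lack of local finiteness of the coned-off Cayley graph is overcome by admitting only those simplices and loops that involve at most one cone vertex.
We impose a similar restriction on generators: we use finite ``unicone subgroups'' (Definition~\ref{defn:unicone}), each of which is supported over a single cone vertex of~$(\Gri,P)$.
They are large enough to separate the points of~$Y$, which suffices for generation when~$F$ is perfect.
They are also small enough for the growth to be governed by the number of cone vertices that a path can meet.
This number is sublinear by work of Bartholdi and Erschler~\cite{BE12}.
The idea of moving non-commuting lamps far apart is also theirs~\cite{BE15}.

For part~(ii), we have to treat an arbitrary generating set, in which there need not be any short relation.
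We pass to a tower of finite quotients and, at each stage, produce many lamp configurations as sums of translates of those from the previous stage.
The difficulty is that these sums may coincide, and losing a fixed proportion of the entropy at every stage would be fatal.
We arrange that the sums project onto a set containing lines in many directions over a large finite field.
Dvir's polynomial method for the Kakeya problem~\cite{Dvir09} then shows that the losses are summable (Proposition~\ref{prop:sumset}).
Kakeya sets play a similar role in the randomness mergers of Dvir and Wigderson~\cite{DW11}.

Apart from textbook facts on~$\Gri$, the only result we use without proof is Theorem~\ref{thm:BE}.
Our examples retract onto~$\Gri$ and hence are not finitely presented.
We do not know whether uniform exponential growth is a quasi-isometry invariant among finitely presented groups.

\section{Wreath products of group pairs}

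We describe the Cayley graph of a wreath product in terms of the underlying group pair.
All actions are on the left.

Let~$(G,Q)$ be a group pair and let~$S$ be a finite generating set of~$G$.
The \emph{coned-off Cayley graph} is obtained from the Cayley graph of~$G$ by adding a \emph{cone vertex} for every coset in~$Y=G/Q$ and joining each~$g\in G$ to~$gQ$.
Let~$F$ be a finite group.
The \emph{standard generating set} of~$F\wr_Y G$ consists of~$S$ and the non-trivial functions supported at the coset~$Q$.
The corresponding \emph{standard Cayley graph} has vertices~$(\varphi,g)\in F^{(Y)}\times G$ and edges of two kinds.
An edge either keeps~$\varphi$ and moves~$g$ along an edge of the Cayley graph of~$G$, or keeps~$g$ and changes~$\varphi$ arbitrarily at the one cone vertex~$gQ$ adjacent to~$g$.

The following is the case of a single subgroup of a definition from~\cite{LSS26}.

\begin{defn}
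	Group pairs~$(G,Q)$ and~$(G',Q')$ are \emph{strongly quasi-isometric} if there are a quasi-isometry~$f_1\colon G\to G'$, a bijection~$f_2\colon G/Q\to G'/Q'$, and a constant~$M$ such that~$f_1(A)$ and~$f_2(A)$ have Hausdorff distance at most~$M$ for every~$A\in G/Q$.
\end{defn}

The next statement is Dyubina's observation~\cite{Dyubina00}, formulated for pairs.

\begin{prop}
\label{prop:wreath_QI}
	Let~$(G,Q)$ be a group pair, let~$Y\coloneqq G/Q$, and let~$F$ and~$F'$ be finite groups.
	The following hold:
	\begin{enumerate}[label=\enum]
		\item If~$|F|\le|F'|$, then the standard Cayley graph of~$F\wr_Y G$ embeds into that of~$F'\wr_Y G$. If~$|F|=|F'|$, then the two graphs are isomorphic;
		\item If~$|F|=|F'|$ and~$(G,Q)$ is strongly quasi-isometric to~$(G',Q')$, then the groups $F\wr_Y G$ and~$F'\wr_{G'/Q'}G'$ are quasi-isometric.
	\end{enumerate}
	\begin{proof}
		Choose an injection of sets~$\beta\colon F\to F'$ with~$\beta(1)=1$.

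		(i) The map~$(\varphi,g)\mapsto(\beta\circ\varphi,g)$ is injective and preserves both kinds of edges.
		If~$\beta$ is bijective, then~$\beta^{-1}$ gives the inverse map.

		(ii) Consider the map~$(\varphi,g)\mapsto(\beta\circ\varphi\circ f_2^{-1},f_1(g))$.
		The endpoints of an edge of the first kind are sent to vertices at uniformly bounded distance.
		For an edge of the second kind, the images are joined by walking from~$f_1(g)$ to the coset~$f_2(gQ)$, changing one value, and walking back.
		This takes at most~$2M+1$ steps.
		Hence the map is coarsely Lipschitz.
		The same construction, applied to~$\beta^{-1}$, $f_2^{-1}$, and a quasi-inverse of~$f_1$, yields a coarsely Lipschitz coarse inverse.
	\end{proof}
\end{prop}

\section{Two group pairs from the Grigorchuk group}

In this section, we define the pairs~$(\Gri,P)$ and~$(\Gri,Q)$ and collect the properties that we need.
A general reference for~$\Gri$ is~\cite[Chapter~VIII]{Harpe00}.

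Let~$T=\{0,1\}^*$ be the rooted binary tree of finite words.
For an automorphism~$g$ of~$T$ and~$u\in T$, the \emph{section}~$g|_u$ is defined by~$g(uw)=g(u)\,g|_u(w)$.
If~$g$ fixes~$0$ and~$1$, we write~$g=(g|_0,g|_1)$.
The group~$\Gri$ is generated by the involution~$a$ that changes the first letter of every word and by the involutions
\[
	b=(a,c),\qquad c=(a,d),\qquad d=(1,b).
\]
It is an infinite torsion group of subexponential growth and is not finitely presented.
The set~$\{1,b,c,d\}$ is a subgroup.
We write~$\ell(g)$ for the word length with respect to~$\{a,b,c,d\}$.
We use two standard facts:
\begin{itemize}
	\item For~$g\in\Gri$ and~$u\in\{0,1\}$, we have~$g|_u\in\Gri$ and~$\ell(g|_u)\le(\ell(g)+1)/2$.
	\item Let~$t\coloneqq(ab)^2=(ca,ac)$.
	For every~$u\in T$, the automorphism~$u\ast t$ that acts as~$t$ on the subtree~$uT$ and trivially elsewhere lies in~$\Gri$.
	This holds because~$\Gri$ is regular branch over the normal closure of~$t$.
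\end{itemize}
Note that~$t$ keeps the first letter and changes the second letter of every word.

\begin{defn}
\label{defn:pair}
	Let~$\xi$ be the ray~$111\cdots$, let~$P$ be its stabiliser in~$\Gri$, and let $X\coloneqq\Gri\xi\cong\Gri/P$.
	For~$n\ge0$, set
	\[
		j_n\coloneqq\lfloor\sqrt n\rfloor,\qquad k_n\coloneqq n-j_n,\qquad
		\Theta_n\coloneqq\bigl\{1^{k_n}w\bigm| w\in\{0,1\}^{j_n}\bigr\}.
	\]
	The sequence~$(k_n)_n$ is non-decreasing, so~$\Theta\coloneqq\bigcup_n\Theta_n$ is a subtree of~$T$.
	It contains the ray~$\xi$.
	We define~$Q$ to be the pointwise stabiliser of~$\Theta$ in~$\Gri$ and set~$Y\coloneqq\Gri/Q$.
\end{defn}

We identify~$Y$ with the set of maps~$\Theta\to T$ that are restrictions of elements of~$\Gri$.
The coset~$Q$ corresponds to the inclusion, which we denote by~$y_0$.
Evaluation at~$\xi$ is a $\Gri$-map~$Y\to X$.
Note that~$P$ preserves each set~$\Theta_n$.

We begin with the pair~$(\Gri,P)$.
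For a word~$w=s_1\cdots s_k$ in~$a,b,c,d$, let~$\overline w$ be the element of~$\Gri$ that it represents and let
\[
	O(w)\coloneqq\{s_1\cdots s_i\,\xi\mid 0\le i\le k\}\subset X.
\]
This is the set of cone vertices adjacent to the path~$w$ in the coned-off Cayley graph of~$(\Gri,P)$.
It is called the inverted orbit of~$w$ in~\cite{BE12}.

\begin{thm}[Bartholdi--Erschler~\cite{BE12}]
\label{thm:BE}
	There are constants~$C_0$ and~$\alpha\in(0,1)$ such that, for every~$n\ge1$, the ball of radius~$n$ in the standard Cayley graph of~$(\IZ/2)\wr_X\Gri$ has at most~$2^{C_0n^\alpha}$ elements.
\end{thm}

\begin{lem}
\label{lem:cones}
	There is a constant~$C$ such that the following hold for every~$n\ge1$:
	\begin{enumerate}[label=\enum]
		\item Every word~$w$ of length at most~$n$ satisfies~$|O(w)|\le Cn^\alpha$;
		\item The words~$w$ of length at most~$n$ give at most~$2^{Cn^\alpha}$ pairs~$(O(w),\overline w)$.
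	\end{enumerate}
	\begin{proof}
		Let~$A\subset O(w)$ and let~$\mathbf 1_A$ be its indicator function.
		By following~$w$ and switching each lamp of~$A$ once, we see that the element~$(\mathbf 1_A,\overline w)$ of~$(\IZ/2)\wr_X\Gri$ has length at most~$2n+1\le 3n$.
		Both claims follow from Theorem~\ref{thm:BE} with~$C\coloneqq3C_0$: for~(i) let~$A$ vary, and for~(ii) take~$A=O(w)$.
	\end{proof}
\end{lem}

For~$m\ge1$, let~$R_m\le P$ be the pointwise stabiliser of the subtree~$1^mT$ in~$\Gri$.

\begin{lem}
\label{lem:four}
	Let~$m\ge1$ and~$x\in X$.
	The elements~$g\in\Gri$ with~$g\xi=x$ and $\ell(g)\le2^{m-1}$ lie in at most four left cosets of~$R_m$.
	\begin{proof}
		Fix one such element~$g_0$, if there is any.
		For another such element~$g$, the product~$g_0^{-1}g$ fixes~$\xi$ and has length at most~$2^m$.
		Applying the length estimate for sections $m$~times, we find that~$(g_0^{-1}g)|_{1^m}$ has length at most~$1$.
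		It fixes~$\xi$, so it lies in~$\{1,b,c,d\}$.
		If~$g$ and~$g'$ give the same section, then~$g^{-1}g'\in R_m$.
	\end{proof}
\end{lem}

We now turn to the finite quotients of the pair~$(\Gri,Q)$.
Let~$\Gri_n$ be the permutation group induced by~$\Gri$ on the words of length at most~$n$.
Let~$Y_n$ be the finite set of restrictions of elements of~$Y$ to~$\Theta_0\cup\dots\cup\Theta_n$.
Then~$\Gri_n$ acts on~$Y_n$, and restriction gives surjective $\Gri$-maps~$Y\to Y_n\to Y_{n-1}$.

\begin{lem}
\label{lem:free}
	Let~$n\ge4$.
	There is an elementary abelian $2$-subgroup~$D_n\le\Gri_n$ of rank~$2^{j_n-2}$ that acts freely on~$Y_n$ and trivially on~$Y_{n-1}$.
	\begin{proof}
		For~$w\in\{0,1\}^{j_n-2}$, set
		\[
			t_w\coloneqq\prod_{u\in\{0,1\}^{k_n}}(uw)\ast t\ \in\Gri.
		\]
		Since~$uw$ has length~$n-2$, the element~$t_w$ fixes all words of length at most~$n-1$.
		It changes the last letter of a word of length~$n$ exactly if the letters in positions $k_n+1,\dots,n-2$ spell~$w$.
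		Hence the images of the elements~$t_w$ in~$\Gri_n$ form a basis of an elementary abelian $2$-group~$D_n$ that acts trivially on~$Y_{n-1}$.

		Let~$y\in Y_n$.
		The set~$y(\Theta_n)$ consists of all words of length~$n$ that begin with~$y(1^{k_n})$.
		Every non-trivial element of~$D_n$ moves one of these words and therefore moves~$y$.
	\end{proof}
\end{lem}

We also need a diameter bound that does not depend on the generating set.
The argument via Schreier generators is standard, see, e.g.,~\cite{BS92}.

\begin{lem}
\label{lem:diameter}
	Let~$n\ge3$.
	Then~$|\Gri_n|\le2^{2^n}$, and~$\Gri_n$ has diameter at most~$2^{n^2}$ with respect to every generating set.
	\begin{proof}
		For a finite group~$\Gamma$, let~$\Delta(\Gamma)$ be its maximal diameter over all generating sets, and set~$\mu(\Gamma)\coloneqq2\Delta(\Gamma)+1$.
		Let~$N$ be a normal subgroup of~$\Gamma$ and fix a generating set of~$\Gamma$.
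		There is a transversal for~$N$ consisting of elements of length at most~$\Delta(\Gamma/N)$.
		The associated Schreier generators of~$N$ have length at most~$\mu(\Gamma/N)$.
		Hence $\Delta(\Gamma)\le\Delta(\Gamma/N)+\mu(\Gamma/N)\Delta(N)$, that is,
		\[
			\mu(\Gamma)\le\mu(\Gamma/N)\,\mu(N).
		\]

		For~$i=0,\dots,n-1$, the kernel~$N_i$ of~$\Gri_{i+1}\to\Gri_i$ is an elementary abelian $2$-group of rank at most~$2^i$.
		This gives the bound on the order.
		Every generating set of~$N_i$ contains a basis, so~$\mu(N_i)\le2^{i+1}+1\le2^{i+2}$.
		Thus~$\mu(\Gri_n)\le2^{n(n+3)/2}\le2^{n^2}$.
	\end{proof}
\end{lem}

\section{Growth of the wreath products}

We prove the two parts of Theorem~\ref{thm:main_intro}.
Throughout, $Y$ is the $\Gri$-set from Definition~\ref{defn:pair}.

\subsection{Perfect lamp groups}

We construct generating sets whose growth rates tend to~$1$.
Each of their elements either lies in~$\Gri$ or changes lamps over only one cone vertex of the pair~$(\Gri,P)$.

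\begin{defn}
\label{defn:unicone}
	Let~$F$ be a finite group and let~$x\in X$.
	A \emph{unicone subgroup at~$x$} is a finite subgroup of~$F^{(Y)}$ all of whose elements are supported in the fibre of~$Y\to X$ over~$x$.
\end{defn}

If~$U$ is a unicone subgroup at~$x$ and~$g\in\Gri$, then~$gUg^{-1}$ is a unicone subgroup at~$gx$.
Unicone subgroups at distinct cone vertices commute.

\begin{lem}
\label{lem:unicone_generators}
	Let~$F$ be a finite perfect group generated by~$f_1,\dots,f_s$.
	Let~$m\ge1$ and set~$N_m\coloneqq2m\cdot4^{\sqrt{2m}}$.
	There are unicone subgroups~$U_1,\dots,U_s$ at points $x_1,\dots,x_s\in X$ such that the following hold:
	\begin{enumerate}[label=\enum]
		\item The functions in~$U_i$ take values in~$\langle f_i\rangle$, and~$|U_i|\le|F|^{N_m}$;
		\item The group~$R_m$ normalises every~$U_i$;
		\item If~$i\neq i'$ and~$g\in\Gri$ satisfies~$\ell(g)\le2^m$, then~$gx_i\neq x_{i'}$;
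		\item The subgroups~$\Gri,U_1,\dots,U_s$ generate~$F\wr_Y\Gri$.
	\end{enumerate}
	\begin{proof}
		Let~$E\coloneqq R_my_0$, a subset of the fibre over~$\xi$.
		For~$n\ge2m$ we have $k_n\ge k_{2m}\ge m$, so~$R_m$ fixes~$\Theta_n$ pointwise.
		Hence an element of~$E$ is determined by the permutations that it induces on~$\Theta_0,\dots,\Theta_{2m-1}$.
		In particular, $E$ is finite.
		For~$n<2m$ and~$z,z'\in\Theta_n$, we define the \emph{cell}
		\[
			E_{z,z'}\coloneqq\{y\in E\mid y(z)=z'\}.
		\]
		There are at most~$\sum_{n<2m}4^{j_n}\le N_m$ cells.
		They are permuted by~$R_m$, because $gE_{z,z'}=E_{z,g(z')}$ for~$g\in R_m$.
		The intersection of all cells~$E_{z,z}$ is~$\{y_0\}$.

		For~$f\in F$ and~$A\subset E$, let~$f_A\in F^{(Y)}$ be the function with value~$f$ on~$A$ and value~$1$ elsewhere.
		Let~$U_i'$ be generated by the functions~$(f_i)_A$, where~$A$ ranges over the cells.
		This is an abelian unicone subgroup at~$\xi$ that satisfies~(i) and~(ii).

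		For~$k\ge m$, the element~$1^k\ast t$ commutes with~$R_m$, since it acts trivially outside~$1^mT$.
		It sends~$\xi$ to a ray beginning with~$1^{k+1}0$, and these rays are pairwise distinct.
		Balls in~$\Gri$ are finite, so we can successively choose elements~$g_1,\dots,g_s$ of this form such that the points~$x_i\coloneqq g_i\xi$ satisfy~(iii).
		Then~$U_i\coloneqq g_iU_i'g_i^{-1}$ is a unicone subgroup at~$x_i$ that still satisfies~(i) and~(ii).

		Let~$H$ be the subgroup generated by~$\Gri,U_1,\dots,U_s$.
		It contains every~$U_i'$, and so it contains~$F_A\coloneqq\{f_A\mid f\in F\}$ for every cell~$A$.
		We have~$[f_A,f'_{A'}]=[f,f']_{A\cap A'}$.
		As~$F$ is perfect, it follows that~$[F_A,F_{A'}]=F_{A\cap A'}$ for all~$A,A'\subset E$.
		Intersecting the cells~$E_{z,z}$ one at a time, we obtain~$F_{\{y_0\}}\le H$.
		Thus~$H$ contains the standard generating set, which proves~(iv).
	\end{proof}
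\end{lem}

Balls of a suitable radius in these generating sets can be counted by means of cone vertices.

\begin{prop}
\label{prop:count}
	In the situation of Lemma~\ref{lem:unicone_generators}, set
	\[
		S_m\coloneqq\{a,b,c,d\}\cup U_1\cup\dots\cup U_s
		\qquad\text{and}\qquad n\coloneqq2^{m-1}.
	\]
	Then~$\log_2\gamma_{S_m}(n)\le\bigl(1+4sN_m\log_2|F|\bigr)\,Cn^\alpha$, with~$C$ and~$\alpha$ as in Lemma~\ref{lem:cones}.
	\begin{proof}
		We claim that the subgroups~$gU_ig^{-1}$ with~$\ell(g)\le n$ and~$1\le i\le s$ commute with each other.
		Two of them with the same index~$i$ take values in the same cyclic group.
		Two of them with different indices are unicone subgroups at distinct cone vertices, by Lemma~\ref{lem:unicone_generators}~(iii).
		This proves the claim.

		For~$x\in X$, let~$\Lambda_x$ be generated by the subgroups~$gU_ig^{-1}$ with~$\ell(g)\le n$, $g\xi=x$, and~$1\le i\le s$.
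		By Lemma~\ref{lem:unicone_generators}~(ii), the subgroup~$gU_ig^{-1}$ depends only on~$i$ and the coset~$gR_m$.
		By Lemma~\ref{lem:four}, at most~$4s$ subgroups occur.
		Therefore $|\Lambda_x|\le|F|^{4sN_m}$, and the groups~$\Lambda_x$ commute with each other.

		Consider a word of length at most~$n$ in the symmetric set~$S_m$.
		Let~$w$ be the word obtained by deleting the letters from~$U_1\cup\dots\cup U_s$.
		The original word represents an element~$(\varphi,\overline w)$, where~$\varphi$ is a product of conjugates of the deleted letters by prefixes of~$w$.
		Thus~$\varphi$ lies in the group generated by the~$\Lambda_x$ with~$x\in O(w)$.
		This group depends only on~$O(w)$, and by Lemma~\ref{lem:cones}~(i) its order is at most~$|F|^{4sN_mCn^\alpha}$.
		By Lemma~\ref{lem:cones}~(ii), there are at most~$2^{Cn^\alpha}$ possibilities for~$(O(w),\overline w)$.
	\end{proof}
\end{prop}

\begin{thm}
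\label{thm:nonuniform}
	Let~$F$ be a finite perfect group.
	Then~$\inf_S\omega(F\wr_Y\Gri,S)=1$, where~$S$ ranges over the finite generating sets.
	\begin{proof}
		The set~$S_m$ is a finite generating set by Lemma~\ref{lem:unicone_generators}~(iv).
		For~$n=2^{m-1}$, Proposition~\ref{prop:count} gives
		\[
			\log_2\omega(F\wr_Y\Gri,S_m)\le\frac{\log_2\gamma_{S_m}(n)}{n}
			\le C\bigl(1+4sN_m\log_2|F|\bigr)\,2^{-(1-\alpha)(m-1)}.
		\]
		Since~$N_m=2m\cdot4^{\sqrt{2m}}$ and~$\alpha<1$, the right-hand side tends to~$0$ as~$m\to\infty$.
	\end{proof}
\end{thm}

\subsection{Sums of translates}

This subsection does not involve the group~$\Gri$.
We show that sums of translates of a set of vectors in a free permutation module take almost as many values as one could hope for.
The first step is a version of Dvir's theorem~\cite{Dvir09} for an arbitrary set of directions, proved by his method.

\begin{lem}
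\label{lem:Kakeya}
	Let~$q$ be a prime power, let~$N\ge1$, and let~$\Omega$ and~$K$ be subsets of~$\IF_q^N$.
	Suppose that for every~$\eta\in\Omega$ there is~$u\in\IF_q^N$ such that~$u+\lambda\eta\in K$ for all~$\lambda\in\IF_q$.
	Then~$|K|\ge|\Omega|/N^N$.
	\begin{proof}
		We may assume that~$\Omega$ is non-empty.
		Order the monomials in~$x_1,\dots,x_N$ lexicographically.
		Call a monomial \emph{standard} if, as a function on~$\Omega$, it is not a linear combination of smaller monomials.
		The standard monomials form a basis of the space of functions~$\Omega\to\IF_q$, so there are~$|\Omega|$ of them.
		A divisor of a standard monomial is standard.
		Since~$x_i^q$ and~$x_i$ define the same function, all exponents in a standard monomial are at most~$q-1$.
		Hence
		\[
			\prod_i x_i^{a_i}\longmapsto\prod_i x_i^{\lfloor a_i/N\rfloor}
		\]
		maps standard monomials to standard monomials of total degree at most~$q-1$.
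		The fibres of this map have at most~$N^N$ elements.
		So there are at least~$|\Omega|/N^N$ standard monomials of total degree at most~$q-1$.

		It suffices to show that these are linearly independent as functions on~$K$.
		Suppose that a non-trivial linear combination~$\psi$ of them vanishes on~$K$.
		Let~$k<q$ be its degree and let~$\psi_k$ be its homogeneous part of degree~$k$.
		For~$\eta\in\Omega$ and the corresponding~$u$, the polynomial~$\psi(u+\lambda\eta)$ in~$\lambda$ has degree at most~$k$ and~$q$ roots, so it is zero.
		Its coefficient of~$\lambda^k$ is~$\psi_k(\eta)$.
		Thus~$\psi_k$ is a non-trivial combination of standard monomials that vanishes on~$\Omega$, a contradiction.
	\end{proof}
\end{lem}

For a set~$Z$, let~$\IF_2[Z]$ be the $\IF_2$-vector space with basis~$Z$.
A map of sets induces a linear map between these spaces.
If a group~$D$ acts on~$Z$ and~$V\subset\IF_2[Z]$, we write $DV\coloneqq\{\delta\cdot v\mid\delta\in D,\ v\in V\}$.

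\begin{lem}
\label{lem:one_step}
	Let~$r,h\ge1$ be integers.
	Let~$D$ be an elementary abelian $2$-group of rank~$r$ that acts freely on a finite set~$Z$.
	Let~$V\subset\IF_2[Z]$ consist of~$2^h$ vectors with distinct images in~$\IF_2[D\backslash Z]$.
	Then at least~$2^{h(r-2\log_2(2h))}$ vectors are sums of~$r$ elements of~$DV$.
	\begin{proof}
		Set~$N\coloneqq2h$.
		A uniformly random linear map~$\IF_2[D\backslash Z]\to\IF_2^N$ identifies two given distinct vectors with probability~$2^{-N}$, and~$V$ contains fewer than~$2^N$ pairs of distinct vectors.
		Hence there is a $D$-invariant linear map $\rho\colon\IF_2[Z]\to\IF_2^N$ that is injective on~$V$.

		Set~$q\coloneqq2^r$, identify~$D$ with the additive group of~$\IF_q$, and view~$\IF_2^N$ as a subset of~$\IF_q^N$.
		Choose a set~$Z'$ of representatives of the $D$-orbits in~$Z$.
		As the action is free, there is a unique $\IF_2$-linear map~$\pi\colon\IF_2[Z]\to\IF_q^N$ with
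		\[
			\pi(\delta\cdot z)=\delta\,\rho(z)\qquad\text{for all }\delta\in D,\ z\in Z',
		\]
		where the right-hand side is a scalar multiple.
		Checking on basis vectors shows that
		\[
			\pi(\delta\cdot v)=\pi(v)+\delta\,\rho(v)\qquad\text{for all }\delta\in D,\ v\in\IF_2[Z].
		\]

		Let~$K$ be the image under~$\pi$ of the set of sums of~$r$ elements of~$DV$.
		Let $e_1,\dots,e_r$ be a basis of~$\IF_q$ over~$\IF_2$.
		For all~$v_1,\dots,v_r\in V$ and~$\lambda\in\IF_q$, the set~$K$ contains
		\[
			\pi\Bigl(\sum_{i=1}^r(\lambda e_i)\cdot v_i\Bigr)
			=\sum_{i=1}^r\pi(v_i)+\lambda\sum_{i=1}^re_i\,\rho(v_i).
		\]
		The vector~$\sum_ie_i\,\rho(v_i)$ determines every~$\rho(v_i)\in\IF_2^N$ and hence every~$v_i$.
		So there are~$2^{rh}$ such vectors, and Lemma~\ref{lem:Kakeya} yields~$|K|\ge2^{rh}/(2h)^{2h}$.
	\end{proof}
\end{lem}

We iterate this estimate along a direct product decomposition.

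\begin{prop}
\label{prop:sumset}
	Let~$e,h,k,r\ge1$ be integers with~$2\log_2(2hr^e)\le k<r$.
	Let~$D$ be an elementary abelian $2$-group of rank~$er$ that acts freely on a finite set~$Z$.
	Let $V\subset\IF_2[Z]$ consist of~$2^h$ vectors with distinct images in~$\IF_2[D\backslash Z]$.
	Then at least $2^{h(r-k)^e}$ vectors are sums of~$r^e$ elements of~$DV$.
	\begin{proof}
		Write~$D=B_1\times\dots\times B_e$ with factors of rank~$r$.
		For~$i=0,\dots,e$, set $Z_i\coloneqq(B_{i+1}\times\dots\times B_e)\backslash Z$.
		Then~$Z_0=D\backslash Z$ and~$Z_e=Z$, and~$B_i$ acts freely on~$Z_i$ with quotient~$Z_{i-1}$.

		We construct sets~$V_i\subset\IF_2[Z]$ of~$2^{h(r-k)^i}$ vectors that have distinct images in~$\IF_2[Z_i]$ and are sums of~$r^i$ elements of~$DV$.
		Start with~$V_0\coloneqq V$.
		Given~$V_{i-1}$, apply Lemma~\ref{lem:one_step} to the action of~$B_i$ on~$Z_i$ and to the image of~$V_{i-1}$ in~$\IF_2[Z_i]$.
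		Since~$2\log_2\bigl(2h(r-k)^{i-1}\bigr)\le k$, the sums of~$r$ elements of~$B_iV_{i-1}$ have at least~$2^{h(r-k)^i}$ distinct images in~$\IF_2[Z_i]$.
		We choose~$V_i$ among these sums.
		The set~$V_e$ proves the claim.
	\end{proof}
\end{prop}

\subsection{Lamp groups with a quotient of order two}

We bound the growth rate of
\[
	W\coloneqq(\IZ/2)\wr_Y\Gri=\IF_2[Y]\rtimes\Gri
\]
from below by means of its finite quotients~$W_n\coloneqq\IF_2[Y_n]\rtimes\Gri_n$.
The restriction maps~$Y\to Y_n\to Y_{n-1}$ induce surjective homomorphisms~$W\to W_n\to W_{n-1}$.

\begin{defn}
	Let~$S$ be a finite generating set of~$W$, and equip each~$W_n$ with the word metric given by the image of~$S$.
	A pair of positive integers~$(h,L)$ is \emph{attained at level~$n$} if at least~$2^h$ elements of the subgroup~$\IF_2[Y_n]\le W_n$ have length at most~$L$.
\end{defn}

Fix an integer~$n_0\ge4$ such that, for all~$n\ge n_0$, we have
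\begin{equation}
\label{eqn:n0}
	n^7\le2^{j_n-2}\qquad\text{and}\qquad2\log_2\bigl(2\cdot4^nn^{6n^2}\bigr)\le n^3.
\end{equation}
Set~$h_{n_0}\coloneqq4^{n_0}$ and~$L_{n_0}\coloneqq|W_{n_0}|$.
For~$n>n_0$, define
\begin{equation}
\label{eqn:recursion}
	h_n\coloneqq(n^6-n^3)^n\,(h_{n-1}-2^n)
	\qquad\text{and}\qquad
	L_n\coloneqq n^{6n}\,\bigl(L_{n-1}+3\cdot2^{n^2}\bigr).
\end{equation}
These numbers do not depend on any generating set.
For~$n\ge n_0$, we write $\Pi_n\coloneqq\prod_{i=n_0+1}^ni^{6i}$.

\begin{lem}
\label{lem:numbers}
	The following hold:
	\begin{enumerate}[label=\enum]
		\item For every~$n\ge n_0$, we have~$4^n\le h_n\le4^{n_0}\Pi_n$;
		\item There is a constant~$\kappa>0$ such that~$h_n\ge\kappa L_n$ for every~$n\ge n_0$.
	\end{enumerate}
	\begin{proof}
		(i) The upper bound is immediate from~\eqref{eqn:recursion}.
		If~$n>n_0$ and~$h_{n-1}\ge4^{n-1}$, then~$h_{n-1}-2^n\ge4^{n-1}/2$.
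		Since~$(n^6-n^3)^n\ge8$, the lower bound follows by induction.

		(ii) By~\eqref{eqn:recursion}, we have
		\[
			\frac{h_n}{\Pi_n}=4^{n_0}\prod_{i=n_0+1}^n\Bigl(1-\frac1{i^3}\Bigr)^i\Bigl(1-\frac{2^i}{h_{i-1}}\Bigr)
			\qquad\text{and}\qquad
			\frac{L_n}{\Pi_n}=L_{n_0}+3\sum_{i=n_0+1}^n\frac{2^{i^2}}{\Pi_{i-1}}.
		\]
		The product decreases to a positive limit, because~$(1-i^{-3})^i\ge1-i^{-2}$ and, by part~(i), $2^i/h_{i-1}\le2^{2-i}$.
		The sum is bounded, because the ratio~$2^{2i+1}/i^{6i}$ of consecutive terms tends to~$0$.
	\end{proof}
\end{lem}

\begin{prop}
\label{prop:attained}
	For every finite generating set~$S$ of~$W$ and every~$n\ge n_0$, the pair~$(h_n,L_n)$ is attained at level~$n$.
	\begin{proof}
		We use induction on~$n$.
		By Lemma~\ref{lem:free} and~\eqref{eqn:n0}, we have~$|Y_{n_0}|\ge2^{n_0^7}\ge h_{n_0}$.
		Every element of~$W_{n_0}$ has length at most~$|W_{n_0}|$.
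		This settles the case~$n=n_0$.

		Let~$n>n_0$ and suppose that~$(h_{n-1},L_{n-1})$ is attained at level~$n-1$.
		Lifting words, we obtain~$2^{h_{n-1}}$ elements of~$W_n$ of length at most~$L_{n-1}$ with distinct images in~$W_{n-1}$.
		Set~$h\coloneqq h_{n-1}-2^n$, which is a positive integer by Lemma~\ref{lem:numbers}~(i).
		Since~$|\Gri_n|\le2^{2^n}$, we can choose~$2^h$ of these elements with the same image~$g\in\Gri_n$.
		By Lemma~\ref{lem:diameter}, the element~$g^{-1}$ has a preimage in~$W_n$ of length at most~$2^{n^2}$.
		We multiply the chosen elements on the right by this one preimage.
		The result is a set~$V\subset\IF_2[Y_n]$ of~$2^h$ elements of length at most~$L_{n-1}+2^{n^2}$ that have distinct images in~$\IF_2[Y_{n-1}]$.

		By Lemma~\ref{lem:free} and~\eqref{eqn:n0}, there is a subgroup~$D\le D_n$ of rank~$n^7$.
		It acts freely on~$Y_n$, and the map~$Y_n\to Y_{n-1}$ factors through~$D\backslash Y_n$.
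		Hence the elements of~$V$ have distinct images in~$\IF_2[D\backslash Y_n]$.
		We apply Proposition~\ref{prop:sumset} with
		\[
			e\coloneqq n,\qquad r\coloneqq n^6,\qquad k\coloneqq n^3.
		\]
		Its numerical hypothesis holds by~\eqref{eqn:n0}, since Lemma~\ref{lem:numbers}~(i) gives
		\[
			hr^e\le4^{n_0}\Pi_n\le4^nn^{6n^2}.
		\]
		We conclude that at least~$2^{h_n}$ elements of~$\IF_2[Y_n]$ are sums of~$n^{6n}$ elements of~$DV$.

		It remains to bound their length.
		By Lemma~\ref{lem:diameter}, every~$\delta\in D$ has a preimage in~$W_n$ of length at most~$2^{n^2}$.
		Since~$\IF_2[Y_n]$ is abelian, conjugation by this preimage acts on~$\IF_2[Y_n]$ as~$\delta$.
		So every element of~$DV$ has length at most~$L_{n-1}+3\cdot2^{n^2}$, and a sum of~$n^{6n}$ of them has length at most~$L_n$.
	\end{proof}
\end{prop}

\begin{thm}
\label{thm:uniform}
	Let~$F$ be a finite group that surjects onto~$\IZ/2$.
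	Then~$F\wr_Y\Gri$ has uniform exponential growth.
	\begin{proof}
		Let~$S$ be a finite generating set of~$F\wr_Y\Gri$.
		This group surjects onto~$W$, and the image of~$S$ generates~$W$.
		Balls do not grow under passing to quotients.
		So Proposition~\ref{prop:attained} and Lemma~\ref{lem:numbers}~(ii) give
		\[
			\gamma_S(L_n)\ge2^{h_n}\ge2^{\kappa L_n}\qquad\text{for all }n\ge n_0.
		\]
		As~$L_n\to\infty$, we obtain~$\omega(F\wr_Y\Gri,S)\ge2^\kappa$, and~$\kappa>0$ does not depend on~$S$.
	\end{proof}
\end{thm}

\begin{cor}
\label{cor:exponential}
	For every non-trivial finite group~$F$, the group~$F\wr_Y\Gri$ has exponential growth.
	\begin{proof}
		The group~$W$ has exponential growth by Theorem~\ref{thm:uniform}.
		By Proposition~\ref{prop:wreath_QI}~(i), its standard Cayley graph embeds into that of~$F\wr_Y\Gri$.
	\end{proof}
\end{cor}

This completes the proof of Theorem~\ref{thm:main_intro}.
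It remains to compare two lamp groups of the same order.

\begin{cor}
\label{cor:not_QI}
	The groups~$(\IZ/60)\wr_Y\Gri$ and~$A_5\wr_Y\Gri$ are amenable torsion groups with isomorphic standard Cayley graphs.
	The first has uniform exponential growth and the second has non-uniform exponential growth.
	\begin{proof}
		Both groups have a locally finite normal subgroup with quotient~$\Gri$, so they are amenable and torsion.
		Since~$|A_5|=60$, their standard Cayley graphs are isomorphic by Proposition~\ref{prop:wreath_QI}~(i).
		The group~$\IZ/60$ surjects onto~$\IZ/2$ and the group~$A_5$ is perfect, so Theorem~\ref{thm:main_intro} applies.
	\end{proof}
\end{cor}

\begin{thebibliography}{EMO05}

\bibitem[Bar03]{Bartholdi03}
L.~Bartholdi.
A Wilson group of non-uniformly exponential growth.
\emph{C. R. Math. Acad. Sci. Paris}, 336:549--554, 2003.

\bibitem[BE12]{BE12}
L.~Bartholdi and A.~Erschler.
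Growth of permutational extensions.
\emph{Invent. Math.}, 189:431--455, 2012.

\bibitem[BE15]{BE15}
L.~Bartholdi and A.~Erschler.
Ordering the space of finitely generated groups.
\emph{Ann. Inst. Fourier}, 65:2091--2144, 2015.

\bibitem[BG08]{BG08}
E.~Breuillard and T.~Gelander.
Uniform independence in linear groups.
\emph{Invent. Math.}, 173:225--263, 2008.

\bibitem[BS92]{BS92}
L.~Babai and \'A.~Seress.
On the diameter of permutation groups.
\emph{European J. Combin.}, 13:231--243, 1992.

\bibitem[Dvi09]{Dvir09}
Z.~Dvir.
On the size of Kakeya sets in finite fields.
\emph{J. Amer. Math. Soc.}, 22:1093--1097, 2009.

\bibitem[DW11]{DW11}
Z.~Dvir and A.~Wigderson.
Kakeya sets, new mergers, and old extractors.
\emph{SIAM J. Comput.}, 40:778--792, 2011.

\bibitem[Dyu00]{Dyubina00}
A.~Dyubina.
Instability of the virtual solvability and the property of being virtually torsion-free for quasi-isometric groups.
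\emph{Internat. Math. Res. Notices}, (21):1097--1101, 2000.

\bibitem[EMO05]{EMO05}
A.~Eskin, S.~Mozes, and H.~Oh.
On uniform exponential growth for linear groups.
\emph{Invent. Math.}, 160:1--30, 2005.

\bibitem[GH97]{GH97}
R.~Grigorchuk and P.~de~la Harpe.
On problems related to growth, entropy, and spectrum in group theory.
\emph{J. Dynam. Control Systems}, 3:51--89, 1997.

\bibitem[Gro81]{Gromov81}
M.~Gromov.
\emph{Structures m\'etriques pour les vari\'et\'es riemanniennes}.
Edited by J.~Lafontaine and P.~Pansu. CEDIC, Paris, 1981.

\bibitem[Har00]{Harpe00}
P.~de~la Harpe.
\emph{Topics in geometric group theory}.
University of Chicago Press, 2000.

\bibitem[Har02]{Harpe02}
P.~de~la Harpe.
Uniform growth in groups of exponential growth.
\emph{Geom. Dedicata}, 95:1--17, 2002.

\bibitem[Kou98]{Koubi98}
M.~Koubi.
Croissance uniforme dans les groupes hyperboliques.
\emph{Ann. Inst. Fourier}, 48:1441--1453, 1998.

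\bibitem[LSS26]{LSS26}
K.~Li and L.~J. S\'anchez Salda\~na.
Finiteness properties and quasi-isometry of group pairs.
Preprint, arXiv:2603.06535, 2026.

\bibitem[Osi04]{Osin04}
D.~Osin.
Algebraic entropy of elementary amenable groups.
\emph{Geom. Dedicata}, 107:133--151, 2004.

\bibitem[Wil04]{Wilson04}
J.~S. Wilson.
On exponential growth and uniformly exponential growth for groups.
\emph{Invent. Math.}, 155:287--303, 2004.

\end{thebibliography}

\end{document}
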